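\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cond}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbb P}
\newcommand{\expec}{\mathbb E}
\newcommand{\C}{\mathscr C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\convp}{\stackrel{\mathbb P}{\longrightarrow}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{The critical Boolean model does not percolate}
\author{Claude}
\date{Autonomous unpublished manuscript}

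\begin{document}
\maketitle

\begin{abstract}
The Poisson Boolean model is the basic model of continuum percolation. The absence of an unbounded component at its critical intensity was known in the plane, and for certain bounded radii in high dimensions. We prove it in every dimension $d\geq 2$ and for every radius distribution.

The result follows from a criterion for symmetric Poisson processes of grains of arbitrary shape. There is no percolation at criticality when the mean number of grains of diameter larger than $\ell$ that meet a box of radius $\ell$ does not tend to infinity. This criterion is optimal: in every dimension, we construct models that do percolate at criticality, and for which this mean diverges as slowly as we please. Our proof also gives the law of large numbers for the largest component of the Boolean model in a box, at all intensities.
\end{abstract}

\section{Introduction}
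\label{sec-intro}
The {\it Boolean model}, which goes back to Gilbert \cite{Gil61}, is the union of balls with i.i.d.\ radii centred at the points of a Poisson process of intensity $\lambda$ in $\R^d$. It has an unbounded component when $\lambda$ exceeds a critical value $\lambda_c$. Gou\'er\'e \cite{Gou08} showed that $\lambda_c>0$ precisely when the radii have a finite $d$th moment. See Meester and Roy \cite{MR96} for the general theory. Whether there is an unbounded component {\em at} $\lambda_c$ is one of the oldest questions about the model. For $d=2$, Ahlberg, Tassion and Teixeira \cite{ATT18} showed that there is none. For $d\geq3$, the question has remained open, apart from some cases with bounded radii in high dimensions.

The {\it gluing inequality}, conjectured by Kozma and Nitzan \cite{KN24} and proved in 2026 \cite{Led26,OAI26,BR26,Gou26}, has settled the same question for Bernoulli percolation on $\Z^d$. It allows one to concatenate likely connections without increasing the parameter. To use it, one has to show that a cluster contains a point whose own connections are very likely. On the lattice, such a point is found on a surface that the cluster crosses in many places. Large grains put this scheme in doubt, since they provide connections at all scales, and no finite-size event sees all of them.

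In this paper, we determine how many large grains can be tolerated. The relevant quantity is the mean number $\tau(\ell)$ of grains of diameter larger than $\ell$ that meet a box of radius $\ell$. When $\tau(\ell)$ stays bounded along a subsequence, we show that the critical model does not percolate. This covers balls with any radius distribution of finite $d$th moment, and thus answers the above question. When $\tau(\ell)$ is allowed to diverge, however slowly, we show that the conclusion can fail.

Earlier work, and the parts of our argument that come from it, are discussed in Section \ref{sec-disc}.

\section{Poisson grains at criticality}
\label{sec-general}
In this section, we treat grains of general shape. In Section \ref{sec-model}, we define the model, and in Section \ref{sec-main}, we state our criterion and the gluing inequality. In Section \ref{sec-exits}, we show that a large box is connected to many distant sites, and in Section \ref{sec-relay}, we transfer this property to any large cluster. We complete the proof of the criterion in Section \ref{sec-coarse}, and show that it is optimal in Section \ref{sec-optimal}.

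\paragraph{Notation.} Throughout, $d\geq2$. Distances and diameters refer to the supremum norm $|\cdot|$. Points of $\Z^d$ are called {\em sites}. We write $\convp$ for convergence in probability, and $o_{\prob}(1)$ for a sequence that tends to zero in probability.

\subsection{Grain models}
\label{sec-model}
Let $V$ be either $\R^d$, or the {\em grid} formed by the closed unit segments between nearest neighbours of $\Z^d$. Write $\Lambda_r(x)=\{y\in V\colon |y-x|\leq r\}$ and $\Lambda_r=\Lambda_r(0)$. A {\em grain} is a non-empty, bounded, relatively open subset of $V$. It need not be connected. Let $\nu$ be a measure on the set of grains, equipped with the $\sigma$-algebra generated by the events $\{g\supseteq K\}$ for compact $K$. We make the following assumptions:

\begin{cond}[Regularity of the grain measure]
\label{cond}
~\\
{\bf (a) Symmetry.} The measure $\nu$ is invariant under translations by $\Z^d$, and under permutations and sign changes of the coordinates.\\
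{\bf (b) Local finiteness.} $\nu(g\cap\Lambda_1\neq\varnothing)<\infty$.\\
{\bf (c) Positivity.} $\nu(y\in g)>0$ for every $y\in V$.
\end{cond}

Under $\prob_\lambda$, let $\omega$ be a Poisson process of grains with intensity $\lambda\nu$. Two grains are adjacent when they intersect. A {\em cluster} is the union of the grains in a connected component of the resulting graph. For $O\subseteq V$, let $\C(O;\omega)$ be the union of $O$ and all clusters of $\omega$ that meet $O$. We write $o\leftrightarrow T$ when $\C(\{o\};\omega)$ meets $T$.

We say that $\omega$ {\em percolates} when it has an unbounded cluster with positive probability, and we let $\lambda_c$ be the infimum of those $\lambda$ for which it does. By ergodicity, the probability in question is then 1, so that
\begin{equation}
\label{box-infinity}
\lim_{m\to\infty}\prob_\lambda\big(\C(\Lambda_m;\omega)\text{ is bounded}\big)=0.
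\end{equation}

The grid is included to cover lattice models. For example, replacing each vertex of a lattice animal by its open $\tfrac23$-neighbourhood in the grid gives the Poisson zoo of R\'ath and Rokob \cite{RR22}.

\subsection{Absence of percolation at criticality}
\label{sec-main}
For integers $\ell\geq1$, define
\begin{equation}
\tau(\ell)=\nu\big(\diam g>\ell,\ g\cap\Lambda_\ell\neq\varnothing\big).
\end{equation}
Our main result is as follows:

\begin{theorem}[No percolation at criticality]
\label{thm-main}
Assume Condition \ref{cond}, and assume that
\begin{equation}
\label{tail}
\liminf_{\ell\to\infty}\tau(\ell)<\infty.
\end{equation}
If $\omega$ percolates at intensity $\lambda$, then there exist $\lambda'<\lambda$ and $\ell<\infty$ such that the grains of diameter at most $\ell$ percolate at intensity $\lambda'$. In particular, all clusters are $\prob_{\lambda_c}$-almost surely bounded.
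\end{theorem}

Apart from classical facts, the proof uses one result from the literature. We take it from \cite[Proposition 2.1]{OAI26}; see also \cite[Theorem 1 and Section 1.3]{BR26}:

\begin{theorem}[Gluing inequality for hyperedges]
\label{thm-gluing}
Let each subset of a finite vertex set be open independently, with its own probability in $[0,1]$. Call two vertices connected when they are equal, or are joined by a chain of intersecting open sets. Then, for every vertex $o$ and all non-empty vertex sets $A$ and $T$,
\[
\prob(o\leftrightarrow A,\ o\leftrightarrow T)\geq\prob(o\leftrightarrow A)\min_{a\in A}\prob(a\leftrightarrow T).
\]
\end{theorem}

The {\em cell} of a site $x$ is $\Lambda_{1/2}(x)$, and a set {\em visits} $x$ when it meets this cell. We use Theorem \ref{thm-gluing} in the following form, which is derived in Appendix \ref{app-gluing}:

\begin{lemma}[Gluing inequality for grains]
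\label{lem-gluing}
Let $\omega$ be the union of a finite deterministic collection of grains and a Poisson process of grains of finite total intensity. Let $o$ be a site, $A$ a finite set of sites, and $T$ a union of cells. If $b\geq0$ and $\prob(a\nleftrightarrow T)\leq b$ for all $a\in A$, then $\prob(o\leftrightarrow A,\ o\nleftrightarrow T)\leq b$.
\end{lemma}

In Sections \ref{sec-exits}--\ref{sec-coarse}, we assume Condition \ref{cond} and \eqref{tail}, and we fix a $\lambda$ at which $\omega$ percolates.

\subsection{Many exits from a box}
\label{sec-exits}
Given $\ell$, let $\cH$ be the family of grains of diameter at most $\ell$ that meet $\Lambda_\ell$. For $1\leq i\leq d$ and $\sigma\in\{-1,1\}^d$, define the {\em face}
\[
F_{i,\sigma}=\big\{x\in\Z^d\colon \ell\leq\sigma_ix_i\leq2\ell,\ \ 0\leq\sigma_jx_j\leq2\ell\text{ for }j\neq i\big\}.
\]
The $N=d2^d$ faces cover the shell $\{x\in\Z^d\colon\ell\leq|x|\leq2\ell\}$, and the symmetries in Condition \ref{cond}(a) permute them transitively. We show that $\Lambda_m$ is connected to many sites of each face. It will be essential that this survives the removal of {\em any} family of distant grains of bounded total measure:

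\begin{lemma}[Many exits, after removing distant grains]
\label{lem-exits}
For every $\gamma\in(0,1)$, there is an integer $m\geq1$ with the following property. For every $J<\infty$, there is a $D$ such that, for every $k$, there are arbitrarily large $\ell$, each with a $\lambda'\in(\lambda/2,\lambda)$, for which
\begin{equation}
\label{exits}
\prob_{\lambda'}\big(\C(\Lambda_m;\omega\cap(\cH\setminus\cZ))\text{ visits fewer than $k$ sites of }F\big)\leq\gamma.
\end{equation}
Here $F$ is any face, and $\cZ$ is any family of grains that avoid $\Lambda_D$, with $\nu(\cZ)\leq J$.
\end{lemma}

\begin{proof}
Let $t=1+\liminf_\ell\tau(\ell)$, $\beta=(\gamma/2)^N$ and $\nu_0=\nu(g\cap\Lambda_{1/2}\neq\varnothing)$. Write
\[
R_m=\sup\{|y|\colon y\in\C(\Lambda_m;\omega)\},\qquad \pi(r)=\prob_\lambda(r<R_m<\infty).
\]
For fixed $m$, $\pi(r)\to0$ as $r\to\infty$. By this and \eqref{box-infinity}, we can choose first $m$, then $D\geq m$, and then an arbitrarily large $\ell>D$ with $\tau(\ell)\leq t$, such that each of
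\begin{equation}
\label{three}
e^{\lambda t}\,\prob_\lambda(R_m<\infty),\qquad
e^{\lambda(t+NJ)}\,\pi(D),\qquad
e^{\lambda(t+NJ+Nk\nu_0)}\,\pi(\ell-1)
\end{equation}
is at most $\beta/3$.

Fix $F$ and $\cZ$. For each face $F'$, choose a symmetry that maps $F$ to $F'$, and let $\cZ^*$ be the union of the $N$ images of $\cZ$. Then $\nu(\cZ^*)\leq NJ$, and the grains in $\cZ^*$ avoid $\Lambda_D$. Put $\cH^*=\cH\setminus\cZ^*$ and $C=\C(\Lambda_m;\omega\cap\cH^*)$. Let $Y$ be the number of sites of the shell that $C$ visits. Since $C\subseteq\Lambda_{2\ell}$, their cells cover $C\setminus\Lambda_\ell$.

A grain outside $\cH^*$ that meets $C$ is of one of three kinds. It meets $\Lambda_\ell$ and has diameter larger than $\ell$, or it belongs to $\cZ^*$, or it meets one of the above $Y$ cells. Only the first kind is possible when $C\subseteq\Lambda_D$. Given $\omega\cap\cH^*$, the probability that $\omega$ contains no such grain is therefore at least $e^{-\lambda(t+NJ+Y\nu_0)}$, and at least $e^{-\lambda t}$ when $C\subseteq\Lambda_D$. When there is no such grain, $\C(\Lambda_m;\omega)$ equals the bounded set $C$. Hence, the three quantities in \eqref{three} bound, in this order, the $\prob_\lambda$-probabilities of
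\[
\{C\subseteq\Lambda_D\},\qquad\{C\not\subseteq\Lambda_D,\ Y=0\},\qquad\{1\leq Y\leq Nk\}.
\]
We conclude that $\prob_\lambda(Y\leq Nk)\leq\beta$.

Let $q$ be the $\prob_\lambda$-probability of the event in \eqref{exits}. For each face $F'$, the event that $C$ visits fewer than $k$ sites of $F'$ is decreasing. By symmetry and monotonicity, it has probability at least $q$. Together, these $N$ events imply that $Y\leq Nk$. The Harris--FKG inequality for Poisson processes \cite[Theorem 20.4]{LP17} now gives $q^N\leq\beta$, i.e., $q\leq\gamma/2$. Finally, take $\lambda'\in(\lambda/2,\lambda)$ with $(\lambda-\lambda')\nu(\cH)\leq\gamma/2$.
\end{proof}

\subsection{Extending a large cluster}
\label{sec-relay}
For a site $o$ and $B\subseteq\Z^d$, we write $o\Rightarrow B$ when $\C(\{o\};\omega)$ visits at least $k$ sites of $B$, with $k$ as in the next proposition. We let $B^+$ be the set of sites within distance $\sqrt\ell$ of $B$. The proposition is the main step of the proof:

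\begin{proposition}[Extension step]
\label{prop-relay}
For every $\eta>0$, there are $k$ and arbitrarily large $\ell$, each with a $\lambda'<\lambda$, such that the following holds. Let $B,T\subseteq\Z^d$ be finite, with $1\leq\#B\leq\ell^{d+1}$. Assume that, for every $x\in B^+$, there is a face $F$ with $x+F\subseteq T$. Let $\cF$ be a family of grains with $\nu(\cF)<\infty$ that contains $\cH+x$ for all $x\in B^+$. Let $\omega$ be the union of a finite deterministic collection of grains and a Poisson process of intensity $\lambda'\nu$ on $\cF$. Then, for every site $o$,
\begin{equation}
\label{relay}
\prob(o\Rightarrow B,\ o\nRightarrow T)\leq\eta.
\end{equation}
\end{proposition}

We will mark a sparse set of sites, and explore the cluster of $o$ until it has very likely reached a marked site whose box of radius $m$ is fully covered. This exploration looks at only boundedly many other marked sites, all far away. By Lemma \ref{lem-exits}, the site that we find is then a valid relay point for the gluing inequality, even though it was chosen adaptively.

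\begin{proof}
We proceed in six steps.

\medskip\noindent{\bf Choice of the constants.}
Take $\gamma\in(0,1)$ with $4\gamma+2\sqrt{3\gamma}\leq\eta$, and let $m$ be as in Lemma \ref{lem-exits}. Grains are open, so by Condition \ref{cond}(c), each point of $\Lambda_m$ has a neighbourhood $U$, open in $V$, with $\nu(g\supseteq U)>0$. Finitely many of these, say $U_1,\ldots,U_n$, cover $\Lambda_m$. Their intersection graph is connected, because $\Lambda_m$ is. Choose an integer $M$ such that all the families
\[
\cE_i=\{g\colon U_i\subseteq g\subseteq\Lambda_M\},\qquad 1\leq i\leq n,
\]
have positive measure. Choose $\kappa>0$ so small that
\begin{equation}
\label{kappa}
\kappa n(2M+1)^d\leq1,\qquad \kappa\lambda\sum_{i=1}^n\nu(\cE_i)\leq\gamma.
\end{equation}
Put $\rho=\prod_i(1-e^{-\kappa\lambda\nu(\cE_i)/2})$ and $c_1=(2M+3)^d2^{M+1}$. Choose $K$ with $e^{-\rho K/2}\leq\gamma$, and let $J_0=2c_1K/\gamma$. Let $D$ be given by Lemma \ref{lem-exits} for $J=J_0\,\nu(g\subseteq\Lambda_M)$. Next, choose an integer $k\geq\max\{2,K\}$ so large that $\vep=K/k$ satisfies
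\begin{equation}
\label{eps}
2c_1K\vep\,(2D+2M+1)^d\leq\gamma.
\end{equation}
Finally, take $\ell$ and $\lambda'$ from Lemma \ref{lem-exits}, applied with $\lceil k/\gamma^2\rceil$ in place of $k$. We require that $\ell\geq2M$ and $\ell^{d+1}\sum_{x\in\Z^d\colon|x|>\sqrt\ell}2^{-|x|}\leq1$.

\medskip\noindent{\bf Seeds and marks.}
For $x\in B^+$ and $i\leq n$, let $\xi_{x,i}$ be a Poisson process of intensity $\kappa\lambda'\nu$ on $\cE_i+x\subseteq\cF$. A grain belongs to at most $n(2M+1)^d$ of these families. By \eqref{kappa}, we can thus realise the Poisson part of $\omega$ as the superposition of the $\xi_{x,i}$ and a further Poisson process $\zeta$, all independent. Write $\xi_x=\bigcup_i\xi_{x,i}$.

We generate $\xi_{x,i}$ from two independent ingredients. The first is a copy $\xi^*_{x,i}$ of it that is conditioned to be non-empty. The second is a Bernoulli variable $b_{x,i}$ with mean $\prob(\xi_{x,i}\neq\varnothing)$. We set $\xi_{x,i}=\xi^*_{x,i}$ when $b_{x,i}=1$, and $\xi_{x,i}=\varnothing$ otherwise. Let $S_x$ be the union of all grains in $\xi^*_{x,1},\ldots,\xi^*_{x,n}$, so that
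\[
\Lambda_m(x)\subseteq S_x\subseteq\Lambda_M(x).
\]
Call $x$ a {\em seed} when $b_{x,i}=1$ for all $i$. This has probability at least $\rho$, and it implies that $S_x$ is a single cluster of $\xi_x$.

Give every site the weight $w(x)=2^{-\dist(x,B)}$, and every set of sites the sum of its weights. Then $w(x)\leq2^{|x-y|}w(y)$, and $w(\Z^d\setminus B^+)\leq1$ by our choice of $\ell$. We {\em mark} each $x\in B^+$ with probability $\vep w(x)$, independently of everything else.

\medskip\noindent{\bf The exploration.}
We maintain a discovered set $C$, initially $\{o\}$, and an examined set $X\subseteq C$, initially empty. A site $y$ is {\em active} when $C\cap\Lambda_{1/2}(y)$ is non-empty, and either $y$ has not yet been processed or this intersection has grown since it last was. In each step, we {\em process} the first active site $y$ in some fixed order. This means that we add $C\cap\Lambda_{1/2}(y)$ to $X$, and then add to $C$ all grains of $\omega$ that meet $X$.

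We stop when the set of processed sites has weight at least $k$, or when no site is active. This takes finitely many steps, since $\omega$ is finite. In the second case, $C=\C(\{o\};\omega)$ and all visited sites have been processed. Thus, the final weight of the processed sites is at least $k$ when $o\Rightarrow B$. It is always at most $k+1\leq2k$. The exploration does not use the marks.

We say that $x\in B^+$ is {\em hit} at the first step at which $X$ meets $S_x$. Every processed site in $B^+$ is hit, and $o\leftrightarrow x$ for every seed $x$ that is hit. Let $W$ be the set of sites of $B^+$ within distance $M+1$ of a processed site. Then $W$ contains all sites that are hit, and
\begin{equation}
\label{weight-W}
w(W)\leq2c_1k.
\end{equation}

\medskip\noindent{\bf Finding an isolated marked seed.}
Let $E$ be the event that
\begin{itemize}
\item[(i)] some marked seed is hit;
\item[(ii)] $W$ contains at most $J_0$ marked sites;
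\item[(iii)] any two marked sites in $W$ are at distance more than $D+M$.
\end{itemize}
We claim that
\begin{equation}
\label{E-likely}
\prob(\{o\Rightarrow B\}\setminus E)\leq3\gamma.
\end{equation}

Condition on $\zeta$ and all $\xi^*_{x,i}$. List the sites that are hit as $x_1,x_2,\ldots$, in order of hitting, with ties broken by the fixed order. The variables $b_{x,i}$ do not affect the exploration until $x$ is hit. Thus, given the Bernoulli variables and marks of $x_1,\ldots,x_{j-1}$, the site $x_j$ is determined, and it is a marked seed with probability at least $\rho\vep w(x_j)$. It follows that
\[
\mathbf 1\{\text{none of $x_1,\ldots,x_j$ is a marked seed}\}\,\exp\Big(\rho\vep\sum_{r\leq j}w(x_r)\Big),
\]
kept constant once the list ends, is a supermartingale started at 1. When $o\Rightarrow B$, the sites that are hit have weight at least $k-1\geq k/2$. Hence, the probability that $o\Rightarrow B$ while (i) fails is at most $e^{-\rho K/2}\leq\gamma$.

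The set $W$ is independent of the marks. By \eqref{weight-W} and Markov's inequality, (ii) fails with probability at most $2c_1K/J_0=\gamma$. The expected number of pairs that violate (iii) is at most $2c_1k\vep^2(2D+2M+1)^d$, which is at most $\gamma$ by \eqref{eps}. This proves \eqref{E-likely}. On $E$, we let $x^*$ be the first marked seed that is hit.

\medskip\noindent{\bf The seed is a good relay point.}
Select each site of $T$ with probability $\gamma/k$, independently of everything else, and let $T'$ be the union of the cells of the selected sites. Let $\cG$ be the $\sigma$-algebra generated by $T'$, the marks, and the processes $\xi_x$ for {\em all} marked $x$. Define $h(x)=\prob(x\nleftrightarrow T'\mid\cG)$. We claim that
\begin{equation}
\label{good-relay}
\expec[h(x^*)\mathbf 1_E]\leq3\gamma.
\end{equation}

Obtain $\omega'$ from $\omega$ by replacing $\zeta$, and $\xi_x$ for all unmarked $x$, by independent copies. The left-hand side of \eqref{good-relay} is the probability that $E$ occurs and $x^*\nleftrightarrow T'$ in $\omega'$.

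We now condition on the marks, on $\zeta$, on $W$, and on $(\xi^*_{x,i},b_{x,i})$ for $x\in W$ and $i\leq n$. This determines $E$ and $x^*$. For $x\notin W$, the box $\Lambda_M(x)$ never meets $X$. Therefore, each event $\{W=W_0\}$ depends only on $\zeta$ and the variables indexed by $W_0$. In particular, the processes $\xi_x$ with $x\notin W$ keep their original law under our conditioning. So do $T'$ and the resampled processes.

Assume that $E$ occurs. Let $\Pi\subseteq\omega'$ consist of the resampled processes and of the $\xi_x$ with $x\notin W$ marked. Let $\cZ$ be the family of grains contained in $\Lambda_M(x)$ for some marked $x\in W\setminus\{x^*\}$. By (ii) and (iii), $\nu(\cZ)\leq J$, and these grains avoid $\Lambda_D(x^*)$. Let $\tilde\xi$ be a fresh process with the unconditioned law of $\xi_{x^*}$. On $(\cH+x^*)\setminus\cZ$, the process $\Pi\cup\tilde\xi$ is Poisson with intensity $\lambda'\nu$. Further, $\tilde\xi$ is empty with probability at least $1-\gamma$, by \eqref{kappa}.

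By Lemma \ref{lem-exits}, $\C(\Lambda_m(x^*);\Pi)$ thus visits at least $k/\gamma^2$ sites of $T$ with probability at least $1-2\gamma$. When it does, it misses $T'$ with probability at most $e^{-1/\gamma}\leq\gamma$. Since $\xi_{x^*}\subseteq\omega'$ and $x^*$ is a seed, this set is contained in $\C(\{x^*\};\omega')$. This proves \eqref{good-relay}.

\medskip\noindent{\bf Completion of the proof.}
The set $A=\{x\in B^+\colon h(x)\leq\sqrt{3\gamma}\}$ is $\cG$-measurable. By \eqref{good-relay} and Markov's inequality, $\prob(E,\ x^*\notin A)\leq\sqrt{3\gamma}$. Since $o\leftrightarrow x^*$ on $E$, \eqref{E-likely} gives
\[
\prob(o\Rightarrow B,\ o\nleftrightarrow A)\leq3\gamma+\sqrt{3\gamma}.
\]
Given $\cG$, the configuration $\omega$ is the union of a fixed finite collection and a Poisson process. Lemma \ref{lem-gluing} therefore yields
\[
\prob(o\leftrightarrow A,\ o\nleftrightarrow T')\leq\sqrt{3\gamma}.
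\]
Finally, $T'$ is independent of $\omega$, so that $\prob(o\leftrightarrow T',\ o\nRightarrow T)\leq k\cdot\gamma/k=\gamma$. Adding these three bounds proves \eqref{relay}.
\end{proof}

\subsection{Coarse graining}
\label{sec-coarse}
We identify $v\in\Z^2$ with $(v,0,\ldots,0)\in\Z^d$. Let $\omega_v$ consist of those grains of $\omega$ of diameter at most $\ell$ whose bounding box has its centre in $14\ell v+[-7\ell,7\ell)^d$. These processes are independent. We compare them to planar site percolation, using the exploration scheme of \cite{KN24,OAI26}:

\begin{proposition}[Comparison to site percolation]
\label{prop-coarse}
For every $q\in(0,1)$, there are $\ell$ and $\lambda'<\lambda$ such that the following holds under $\prob_{\lambda'}$, for every $S\subseteq\Z^2$ containing $0$. Let $\mathcal R$ consist of $0$ and of those $v\in S$ for which some cluster of $\bigcup_{u\in S}\omega_u$ meets both $\Lambda_{4\ell}$ and $\Lambda_{4\ell}(14\ell v)$. Then $\mathcal R$ stochastically dominates the open cluster of $0$ in site percolation on $S$ with parameter $1-q$.
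\end{proposition}

\begin{proof}
Put $s=d+14$, $\delta=q/2$ and $\eta=\delta^2/(4s)$. Take $k,\ell,\lambda'$ from Proposition \ref{prop-relay}, with $\ell$ large. Let $M_v$ be the set of sites within distance $3\ell$ of $14\ell v$. Let $o=0$, and let $O=\{y\in V\colon|y|<4\ell\}$, which we use as an extra deterministic grain. For finite $P\subseteq\Z^2$, write $\omega_P=\{O\}\cup\bigcup_{u\in P}\omega_u$.

\medskip\noindent{\bf Moving to a neighbouring block.}
Let $v,v'\notin P$ be neighbours. We claim that, for every value of $\omega_P$,
\begin{equation}
\label{move}
\prob\big(o\Rightarrow M_v\text{ and }o\nRightarrow M_{v'}\text{ in }\omega_{P\cup\{v,v'\}}\ \big|\ \omega_P\big)\leq s\eta.
\end{equation}
Use coordinates in which $M_{v'}$ is centred at the origin and $M_v$ at $(-14\ell,0,\ldots,0)$. Start from $Q_0=[-17\ell,3\ell]\times[-3\ell,3\ell]^{d-1}$. To {\em shrink} a rectangle in direction $i$ means to replace its $i$th side $[-a,b]$ by
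\[
[-\max\{a-\ell,2\ell\},\ \max\{b-\ell,2\ell\}].
\]
Shrink 15 times in direction 1, and then once in every other direction. This gives rectangles $Q_0\supseteq\cdots\supseteq Q_s=[-2\ell,2\ell]^d$. Let $B_j$ be the set of sites within distance $j\sqrt\ell$ of $Q_j$. For large $\ell$, we have $s\sqrt\ell\leq\ell$, $\#B_j\leq\ell^{d+1}$, $M_v\subseteq B_0$ and $B_s\subseteq M_{v'}$.

Suppose that $Q_{j+1}$ arises by shrinking in direction $i$, and let $x\in B_j^+$. Put $\sigma_r=-1$ when $x_r\geq0$, and $\sigma_r=1$ otherwise. Adding an element of $F_{i,\sigma}$ moves each coordinate of $x$ towards zero, and overshoots zero by at most $2\ell$. It moves the $i$th coordinate by at least $\ell$. Hence, $x+F_{i,\sigma}\subseteq B_{j+1}$. Further, all grains in $\cH+x$ lie in $[-20\ell,6\ell]\times[-6\ell,6\ell]^{d-1}$, so that they are assigned to $v$ or $v'$. Proposition \ref{prop-relay} thus applies to each pair $(B_j,B_{j+1})$, and \eqref{move} follows by summing over $j<s$.

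\medskip\noindent{\bf Exploring the blocks.}
We reveal the processes $\omega_v$ one by one, and let $P$ be the set of blocks revealed so far. We start with $v=0$. After that, we always choose a $v\in S\setminus P$ that has a good neighbour, as long as there is one. Having revealed $\omega_v$, we declare $v$ to be {\em good} when $o\Rightarrow M_v$ in $\omega_{P\cup\{v\}}$, and when, for every neighbour $v'\notin P$ of $v$,
\[
f_{v'}:=\prob\big(o\nRightarrow M_{v'}\text{ in }\omega_{P\cup\{v,v'\}}\ \big|\ \omega_{P\cup\{v\}}\big)\leq\delta.
\]

Condition on the history just before $\omega_v$ is revealed, and let $G$ be the event that $o\Rightarrow M_v$ in $\omega_{P\cup\{v\}}$. Then $\prob(G)\geq1-\delta$. For $v=0$, this holds because $O$ covers $M_0$ and $\#M_0\geq k$. For $v\neq0$, the bound held when a neighbour of $v$ was declared good. Since then, $\omega_v$ has not been looked at, and the extra grains can only help. By \eqref{move}, $\expec[f_{v'}\mathbf 1_G]\leq s\eta$. By Markov's inequality, $v$ fails to be good with conditional probability at most
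\[
\delta+4s\eta/\delta=q.
\]
The usual sequential coupling (see \cite[Lemma 1]{GM90}) shows that the set of good blocks dominates the open cluster of $0$ in site percolation on $S$ with parameter $1-q$. All good blocks belong to $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply Proposition \ref{prop-coarse} with $S=\Z^2$, and with $1-q$ above the critical value of site percolation on $\Z^2$. Then $\mathcal R$ is infinite with positive probability. Only finitely many grains meet $\Lambda_{4\ell}$. On this event, the grains of diameter at most $\ell$ therefore have an unbounded cluster at intensity $\lambda'<\lambda$. Percolation at $\lambda_c$ would thus contradict the definition of $\lambda_c$.
\end{proof}

\subsection{Optimality of the tail condition}
\label{sec-optimal}
We next show that \eqref{tail} cannot be replaced by any diverging upper bound on $\tau$:

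\begin{theorem}[Percolation at criticality with slowly diverging tails]
\label{thm-optimal}
Let $d\geq2$, and let $f(\ell)\to\infty$ as $\ell\to\infty$. There is a measure $\nu$ on connected grains in $\R^d$ that satisfies Condition \ref{cond}, is invariant under all translations, and has $\tau(\ell)\leq f(\ell)$ for all large $\ell$, for which $\lambda_c=1$ and $\omega$ percolates at $\lambda=1$.
\end{theorem}

Our grains are cubes that have been hollowed out, so that only a lattice of thin walls remains. We need the following standard fact about solid cubes, whose short proof is in Appendix \ref{app-cubes}:

\begin{lemma}[Sparse multiscale cubes do not percolate]
\label{lem-cubes}
There is a $c=c(d)>0$ such that, for every $L<\infty$, the Poisson process of cubes $z+(-r/2,r/2)^d$ with intensity $c\,r^{-d-1}\,{\rm d}r\,{\rm d}z$ on $[1,L]\times\R^d$ does not percolate.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-optimal}]
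Let
\[
G(r,t)=\big\{x\in(-r/2,r/2)^d\colon\dist(x_i,t\Z)<1\text{ for some }i\big\}.
\]
This set is open. It is connected, since each wall is convex and meets a coordinate axis, while $G(r,t)$ contains the part of each axis inside the cube.

\medskip\noindent{\bf Construction.}
For $n\geq3$, put $a_n=\log(n\log^2n)$. Given $s_{n-1}\leq s_n$, let $L_n=s_ne^{a_n/c}$. The grains of {\em level} $n$ are $z+G(r,s_{n-1}/2)$, with intensity $c\,r^{-d-1}\,{\rm d}r\,{\rm d}z$ on $[s_n,L_n]\times\R^d$. We let $\nu$ be the sum over all levels, and refer to $z+(-r/2,r/2)^d$ as the cube of the grain.

Start with $s_2=s_3=2$, and suppose that levels $3,\ldots,n$ have been defined, with disjoint ranges of $r$. By Lemma \ref{lem-cubes}, there is an $r_n\geq\max\{n,L_n\}$ such that
\begin{equation}
\label{confined}
\prob_1\big(\text{the grains of level at most $n$ connect $\Lambda_n$ to $\R^d\setminus\Lambda_{r_n}$}\big)\leq2^{-n}.
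\end{equation}
Choose $s_{n+1}\geq2^{n+1}(r_n+1)$ so large that $f(\ell)\geq n+1$ for all $\ell\geq s_{n+1}$.

Since $c\int_{s_n}^{L_n}r^{-1}\,{\rm d}r=a_n$, the grains of level $n+1$ satisfy
\begin{equation}
\label{cover}
a_{n+1}(1-2^{-n})^d\leq\nu(\text{cube contains }\Lambda_{r_n})\leq\nu(\text{cube meets }\Lambda_{r_n})\leq a_{n+1}(1+2^{-n})^d.
\end{equation}
Both bounds equal $a_{n+1}+o(1)$.

Grains of higher levels rarely meet $\Lambda_{r_n}$, as their walls are far apart. Indeed, for $t\leq r$, the set of $z$ for which $z+G(r,t)$ meets $\Lambda_u$ has volume at most $4d(r+2u)^d(u+1)/t$. Taking $u=r_{i-2}$ and $t=s_{i-1}/2\geq2^{i-2}(u+1)$, we find that, for $i\geq5$,
\begin{equation}
\label{walls}
\nu(g\text{ has level $i$ and meets }\Lambda_{r_{i-2}})\leq Ca_i2^{-i},
\end{equation}
where $C$ depends only on $d$. This gives Condition \ref{cond}(b), and parts (a) and (c) are clear.

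Let $s_n\leq\ell<s_{n+1}$. Levels below $n$ do not contribute to $\tau(\ell)$. A level $i\in\{n,n+1,n+2\}$ contributes at most $3^da_i$. The remaining levels contribute a bounded amount in total, by \eqref{walls}. Hence, $\tau(\ell)=O(\log n)$, which is at most $f(\ell)$ for large $\ell$.

\medskip\noindent{\bf Percolation at $\lambda=1$.}
We have $\sum_ne^{-a_n}<\infty$. By \eqref{cover} and the Borel--Cantelli lemma, almost surely, for all large $n$, there is a grain $g_{n+1}$ of level $n+1$ whose cube contains $\Lambda_{r_n}$. For large $n$, the cube of $g_n$ contains the origin. Thus, $g_n\subseteq\Lambda_{L_n}\subseteq\Lambda_{r_n}$ lies inside the cube of $g_{n+1}$. Further, $g_n$ contains an axis-parallel segment of length more than $s_n/2$, which is the spacing of the walls of $g_{n+1}$. Therefore, $g_n\cap g_{n+1}\neq\varnothing$, and these grains belong to one unbounded cluster.

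\medskip\noindent{\bf No percolation for $\lambda<1$.}
Now $\sum_ne^{-\lambda a_n}=\infty$, and different levels are independent. By \eqref{cover}, almost surely, there are infinitely many $n$ for which no grain of level $n+1$ meets $\Lambda_{r_n}$. Since $\sum_n\sum_{i\geq n+2}a_i2^{-i}<\infty$, \eqref{walls} shows that, for all large $n$, no grain of level at least $n+2$ meets $\Lambda_{r_n}$ either. The event in \eqref{confined} also fails for all large $n$. We conclude that $\C(\Lambda_n;\omega)\subseteq\Lambda_{r_n}$ for infinitely many $n$, so that all clusters are bounded.
\end{proof}

\section{Application to the Boolean model}
\label{sec-boolean}
In this section, we return to balls. We state the results in Section \ref{sec-bool-results}, prove continuity of the phase transition in Section \ref{sec-bool-cont}, and identify the size of the largest component in a box in Section \ref{sec-bool-giant}.

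\subsection{Model definition and results}
\label{sec-bool-results}
Let $R$ be a random variable with values in $(0,\infty)$. Around each point of a Poisson process of intensity $\lambda$ in $\R^d$, place an open Euclidean ball whose radius is an independent copy of $R$. Almost surely no two balls are tangent, so closed balls would give the same connections. Let $\theta(\lambda)$ be the probability that the origin lies in an unbounded component of the union of the balls.

When $\expec[R^d]=\infty$, the balls cover $\R^d$ for every $\lambda>0$ \cite{Hal85}. Then $\lambda_c=0$, and the critical model is empty. All other radius distributions are covered by the following theorem:

\begin{theorem}[Continuity of the Boolean phase transition]
\label{thm-boolean}
Let $d\geq2$ and $\expec[R^d]<\infty$. Then, almost surely, the Boolean model has no unbounded component at $\lambda=\lambda_c$. Moreover, $\theta$ is continuous on $[0,\infty)$.
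\end{theorem}

Let $v_1\geq v_2\geq\cdots$ be the volumes, divided by $(2n)^d$, of the components of the union of the balls that are contained in $\Lambda_n$. We complete this sequence with zeros.

\begin{theorem}[The giant in the Boolean model]
\label{thm-giant}
Let $d\geq2$ and $\expec[R^d]<\infty$. For every $\lambda\geq0$, as $n\to\infty$,
\[
v_1\convp\theta(\lambda),\qquad v_2\convp0.
\]
\end{theorem}

In the proofs, we use the theorem of Meester and Roy \cite{MR94} that the Boolean model almost surely has at most one unbounded component.

\subsection{Continuity of the phase transition}
\label{sec-bool-cont}
\begin{proof}[Proof of Theorem \ref{thm-boolean}]
Condition \ref{cond} holds, with part (b) following from $\expec[R^d]<\infty$. Further,
\[
\tau(\ell)\leq\expec\big[(2\ell+2R)^d\mathbf 1_{\{2R>\ell\}}\big]\leq6^d\,\expec\big[R^d\mathbf 1_{\{2R>\ell\}}\big]\to0.
\]
The first claim thus follows from Theorem \ref{thm-main}.

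Let $\theta_r(\lambda)$ be the probability that the component of the origin leaves $\Lambda_r$. This event depends only on the balls that meet $\Lambda_r$, so that $\theta_r$ is continuous and non-decreasing in $\lambda$. Hence, $\theta=\inf_r\theta_r$ is right-continuous. We have just shown that it vanishes on $[0,\lambda_c]$.

Left-continuity at $\lambda>\lambda_c$ follows from the argument of van den Berg and Keane \cite{BK84}. Couple all intensities monotonically, and fix $\lambda_1\in(\lambda_c,\lambda)$. By uniqueness, the unbounded component at $\lambda$ contains the one at $\lambda_1$. When the origin lies in the former, it is joined to the latter by finitely many balls. Almost surely, these are all present at some intensity below $\lambda$.
\end{proof}

\begin{remark}[Other shapes]
The shape of the balls plays no role in the first claim. It holds for i.i.d.\ open grains of any shape, when their law is invariant under permutations and sign changes of the coordinates and their diameter has a finite $d$th moment.\hfill$\blacktriangleleft$
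\end{remark}

\subsection{The largest component in a box}
\label{sec-bool-giant}
\begin{proof}[Proof of Theorem \ref{thm-giant}]
We first reduce the claim to a statement about two points, as in van der Hofstad \cite[Theorem 2.2]{Hof21}.

\medskip\noindent{\bf Reduction to two points.}
Let $Z_r$ be the fraction of points $x\in\Lambda_n$ whose component in $\R^d$ leaves $\Lambda_r(x)$. By the ergodic theorem, $Z_r\convp\theta_r$. A component of volume larger than $(2r)^d$ consists entirely of such points. Therefore, $v_1+v_2\leq Z_r+o(1)$ and $\sum_iv_i^2\leq v_1Z_r+o(1)$. Letting $r\to\infty$ gives
\begin{equation}
\label{upper}
v_1+v_2\leq\theta+o_{\prob}(1),\qquad \expec\Big[\sum_iv_i^2\Big]\leq\theta\,\expec[v_1]+o(1).
\end{equation}
This proves the theorem when $\theta=0$, so we assume that $\theta>0$.

Let $x,y$ be independent uniform points of $\Lambda_n$. By Jensen's inequality, they both lie in the unbounded component with probability at least $\theta^2$. We will show that
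\begin{equation}
\label{two-point}
\prob\big(x,y\text{ lie in the unbounded component, but are not joined by balls inside }\Lambda_n\big)\to0.
\end{equation}
Then $\expec[\sum_iv_i^2]\geq\theta^2-o(1)$, so that $\expec[v_1]\geq\theta-o(1)$. Together with \eqref{upper}, this proves the theorem.

\medskip\noindent{\bf Connecting two distant boxes.}
Fix $\vep\in(0,1)$, and take $\ell$ from Proposition \ref{prop-coarse} with $q=\vep/32$. Outside an event of probability $O(\vep)$, both points lie in $\Lambda_{(1-\vep)n}$ and differ by at least $\vep n$ in every coordinate. Fix such $x$ and $y$. Choose $z_0,z_d\in14\ell\Z^d$ within distance $7\ell$ of $x$ and $y$, respectively. Obtain $z_i$ from $z_0$ by replacing its first $i$ coordinates by those of $z_d$.

Fix $i$, and put $L=|z_i-z_{i-1}|/(14\ell)\leq n$ and $H=\lfloor\sqrt n\rfloor$. Consider site percolation with parameter $1-q$ on $S=\{0,\ldots,L\}\times\{0,\ldots,H\}$. If no open path joins $(0,0)$ to $(L,0)$, then, by planar duality, a closed path with diagonal steps allowed joins the bottom side to one of the other three sides. This has probability at most
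\[
\sum_{j=0}^L(8q)^{1+\min\{j,\,L-j,\,H\}}\leq32q+(L+1)2^{-H}=\vep+o(1).
\]
By Proposition \ref{prop-coarse} and symmetry, a chain of balls thus joins $\Lambda_{4\ell}(z_{i-1})$ to $\Lambda_{4\ell}(z_i)$ with probability at least $1-\vep-o(1)$. It stays within distance $O(\ell\sqrt n)$ of the segment between $z_{i-1}$ and $z_i$, and so lies inside $\Lambda_n$ for large $n$.

\medskip\noindent{\bf Joining the chains.}
Let $U_r(z)$ be the event that any two points of $\Lambda_{7\ell}(z)$ whose components leave $\Lambda_r(z)$ are joined by balls contained in $\Lambda_r(z)$. Only finitely many balls meet $\Lambda_{7\ell}(z)$, and the unbounded component is unique. Hence, almost surely, $U_r(z)$ occurs for all large $r$. Fix $r$ with $\prob(U_r(z))\geq1-\vep$.

Let $n$ be large. Suppose that all $d$ chains exist, that $U_r(z_0),\ldots,U_r(z_d)$ occur, and that $x$ and $y$ lie in the unbounded component. Then $x$, the $d$ chains and $y$ are successively joined inside $\Lambda_n$. The probability in \eqref{two-point} is therefore $O(\vep)+o(1)$, with a constant that depends only on $d$. Since $\vep$ is arbitrary, \eqref{two-point} follows.
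\end{proof}

\section{Discussion and open problems}
\label{sec-disc}
We close by comparing our results and proofs to the literature, and by posing some questions.

\paragraph{Earlier results for the Boolean model.}
In the plane, absence of percolation at $\lambda_c$ was proved by Alexander \cite{Ale96} for discs of fixed radius, and in \cite{ATT18} for all radii with a finite second moment. Both proofs rely on planar crossing estimates. In high dimensions, it follows from the lace expansion for fixed radii \cite{HHLM19} and for certain bounded random radii \cite{DH22}. We know of no earlier result at $\lambda_c$ for unbounded radii in any dimension $d\geq3$.

Much more is known away from $\lambda_c$. Duminil-Copin, Raoufi and Tassion \cite{DRT20} proved subcritical sharpness under a moment condition. Dembin and Tassion \cite{DT22} proved, when $\expec[R^d]<\infty$, that a truncated model percolates for each $\lambda>\lambda_c$. Theorem \ref{thm-main} needs only percolation at $\lambda$ itself, and yields percolation at a {\em smaller} intensity. For fixed radii and $\lambda>\lambda_c$, Theorem \ref{thm-giant} is due to Penrose and Pisztora \cite{PP96}, who also give large deviation bounds.

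\paragraph{Relation to proofs on the lattice.}
The overall plan of Sections \ref{sec-exits}--\ref{sec-coarse} is that of Kozma and Nitzan \cite{KN24}, in the form given in \cite{OAI26} and by Pei \cite{Pei26}. It builds on Grimmett and Marstrand \cite{GM90}. From these works, we take the use of symmetry to reach each face, the seeds, the conditioning that turns seeds into relay points, and the exploration of the blocks.

The closest result is Pei's. It treats long-range bond percolation under the analogue of $\liminf\tau(\ell)=0$. Its seeds are attached along a layer that the cluster enters many times, and this needs a large number of layers, each wider than the longest edge in use. Our new ingredients are the stability in Lemma \ref{lem-exits} under the removal of distant grains, and the adaptive search for a seed in Proposition \ref{prop-relay}. They replace the layers. As a result, grains may have any shape and may be as large as the step itself, and \eqref{tail} suffices. Wu and Yang \cite{WY26} have given a different proof for bond percolation on $\Z^d$. Their separation inequality uses that an edge has only two endpoints, and does not directly apply to grains.

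\paragraph{Discontinuous transitions.}
The best-known independent model that percolates at criticality is one-dimensional long-range percolation with inverse-square decay \cite{AN86}. There, $\tau$ is bounded, so that the assumption $d\geq2$ in Theorem \ref{thm-main} is needed. The construction in Theorem \ref{thm-optimal} combines two known effects. The first is that sparse grains on many scales can cover almost everything without percolating \cite{MRS94,Gou08}. The second is that a threshold given by the convergence of a series can be attained, as in random covering problems \cite{She72}.

\paragraph{Open problems.}
We use the reflections and permutations in Condition \ref{cond}(a) to reach every face. Can they be dispensed with? Further, Theorem \ref{thm-optimal} uses grains that are far from convex. It would be interesting to know whether isotropic convex grains can percolate at criticality. Finally, the {\em vacant} set of the Boolean model is not formed by independent hyperedges, so that the gluing inequality is not available for it. Our method says nothing about its critical behaviour.

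\appendix
\section{Further ingredients}
In this appendix, we prove Lemmas \ref{lem-gluing} and \ref{lem-cubes}.

\subsection{The gluing inequality for grains}
\label{app-gluing}
\begin{proof}[Proof of Lemma \ref{lem-gluing}]
We may assume that $A$ and $T$ are non-empty. Let $V_1\subseteq V_2\subseteq\cdots$ be finite sets that contain $A\cup\{o\}$, meet $T$, and exhaust the rational points of $V$. Call $e\subseteq V_n$ open when $e=g\cap V_n$ for some $g\in\omega$. These events are independent, since they concern disjoint families of grains. Thus, Theorem \ref{thm-gluing} applies on $V_n$, with target $T\cap V_n$.

Grains are open, so two intersecting grains share a rational point. Likewise, a grain that meets a cell contains a rational point of that cell. Hence, the connection events on $V_n$ increase to the corresponding events for $\omega$. In the limit, we obtain
\[
\prob(o\leftrightarrow A,\ o\leftrightarrow T)\geq(1-b)\,\prob(o\leftrightarrow A),
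\]
which implies the claim.
\end{proof}

\subsection{Multiscale cubes}
\label{app-cubes}
\begin{proof}[Proof of Lemma \ref{lem-cubes}]
We use the renormalisation argument of Gou\'er\'e \cite{Gou08}. Let $p(u)$ be the probability that cubes of side at most $u$ connect $\Lambda_u$ to the complement of $\Lambda_{4u}$. This event depends only on cubes contained in $\Lambda_{5u}$.

Suppose that the event occurs at scale $10u$, and that no cube with side in $(u,10u]$ meets $\Lambda_{40u}$. Then a chain of cubes of side at most $u$ runs from $\Lambda_{10u}$ to the complement of $\Lambda_{40u}$. Cover the boundaries of $\Lambda_{10u}$ and $\Lambda_{30u}$ by boundedly many boxes of radius $u$, centred on these boundaries. The event at scale $u$ then occurs around one centre on each boundary. Two such centres are at distance at least $20u$, so the two events are independent. Hence, for some $C=C(d)$,
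\[
p(10u)\leq Cp(u)^2+Cc\,\mathbf 1_{\{u<L\}}.
\]
Take $c=1/(4C^2)$ and $u_j=10^j/2$. Since $p(u_0)=0$, induction gives $p(u_j)\leq1/(2C)$ for all $j$. Once $u_j\geq L$, it follows that $p(u_{j+1})\leq p(u_j)/2$. Thus, $p(u_j)\to0$, and no bounded set meets an unbounded cluster.
\end{proof}

\end{document}
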